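\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\fol}{\mathcal F}\newcommand{\E}{\mathcal E}\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}\newcommand{\A}{\mathcal A}\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\im}{Im}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{teor}[prop]{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\title{Homogeneity of Singular Riemannian Foliations on Spheres with Boundaryless Leaf Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine when a closed Singular Riemannian Foliation of a round sphere, whose leaf space has no boundary, is given by an isometric group action. This happens exactly when the leaf space is isometric to the orbit space of some isometric action on a sphere. Equivalently, neither the foliation nor any of its infinitesimal foliations lives on a sphere of dimension at least 8 and has a leaf space of curvature at least 4. The dimension and the codimension of the leaves are arbitrary.
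\end{abstract}
\maketitle

A \emph{Singular Riemannian Foliation} (SRF) is a singular foliation with the property that a geodesic orthogonal to one leaf is orthogonal to every leaf on its way. It is \emph{closed} if its leaves are, and \emph{homogeneous} if they are the orbits of a group of isometries. Near a singular point, an SRF is modeled on an SRF of a round sphere, its \emph{infinitesimal foliation}. Deciding which foliations of spheres are homogeneous is therefore a central problem of the subject.

We solve this problem for closed foliations whose leaf space has no boundary as an Alexandrov space. Among representations this is the typical situation, see \cite{GL1,GKW}. By the \emph{slices} of $\fol$ we mean $\fol$ itself and its infinitesimal foliations. We write $\kappa(\fol)\geq 1$ for the infimum of the sectional curvatures of the principal part of the leaf space.

\begin{main}
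Let $\fol$ be a closed SRF of positive dimension on a round sphere, whose leaf space has no boundary. The following are equivalent:
\begin{itemize}
\item[(a)] $\fol$ is homogeneous.
\item[(b)] The leaf space of $\fol$ is isometric to the quotient of some unit sphere by a compact group of isometries.
\item[(c)] Every slice of $\fol$ on a sphere of dimension $\geq 8$ has $\kappa<4$.
\end{itemize}
\end{main}

Thus homogeneity, which a priori depends on how the leaves sit in the sphere, is a metric property of the leaf space. Applying the theorem to the infinitesimal foliations and then to $\fol$ gives the following.

\begin{cor}
If $\fol$ is as above, its infinitesimal foliations are homogeneous, and one tangent plane of its leaf space has curvature less than $4$, then $\fol$ is homogeneous.
\end{cor}

The Hopf fibration $S^{15}\to S^8$ shows that the number $4$ is optimal. The assumption on the boundary cannot be dropped: the inhomogeneous isoparametric foliations of \cite{FKM} satisfy (b).

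Earlier homogeneity theorems restrict the dimension of the leaves or the type of the foliation. Regular foliations of spheres were classified by Gromoll--Grove \cite{GG} and Lytchak--Wilking \cite{LW}. Radeschi \cite{Ra1} proved homogeneity for singular foliations of dimension at most $3$, and Thorbergsson \cite{Th} for irreducible polar foliations of codimension at least $2$. Inhomogeneous examples of every codimension were built from Clifford systems in \cite{Ra2}, see also \cite{GR}. Their leaf spaces have curvature at least $4$, and our theorem shows that, in the absence of boundary, every inhomogeneous foliation has a slice with this feature. For representations, $\kappa$ was studied in \cite{GL2,Go}, and the problem of reading off properties from the orbit space in \cite{GL1}.

We do not classify the inhomogeneous slices with $\kappa\geq4$. The only ones without boundary that we know are pullbacks of foliations of $S^8$ by the Hopf fibration, and we leave open whether there are others.

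Section \ref{prel} contains background material and a study of generic horizontal lines. In Section \ref{cplx} we complexify the foliation and show that a smallest inhomogeneous slice must have a large null cone. In Section \ref{cases} this leads to two cases, which are treated in Sections \ref{caseI} and \ref{caseII}. The Main Theorem is proved in Section \ref{last}.

\section{Preliminaries}\label{prel}

\subsection{Notation}
Throughout, $\fol$ is a closed SRF with connected leaves on the unit sphere of $V=\RR^n$, extended to $V$ by homotheties. We set $k=\dim\fol$, $q=n-k$ and $r(x)=\scal{x,x}$. The leaf through $p$ is $L_p$, with tangent space $E_p$ and normal space $H_p$ in $V$. In particular $p\in H_p$. A pair $(p,x)$ with $x\in H_p$ is called \emph{horizontal}. The word \emph{generic} means outside a proper algebraic subset.

\subsection{Foliations without boundary}\label{nobdry}
We always assume that $V/\fol$ has no boundary. The infinitesimal foliations inherit this property. If $k>0$ it forces $q\geq3$, since otherwise the leaf space of the sphere is a point or an interval. Hence singular strata have codimension at least $3$ in $V/\fol$ and at least $4$ in $V$, and the regular part of the sphere is simply connected.

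If $k>0$ and the sphere has no singular leaves, then $k\in\{1,3,7\}$ and $k+1$ divides $n$ \cite{LW}. Foliations with $k\leq3$ are homogeneous \cite{GG,Ra1}. For $k>0$ it follows that:
\begin{itemize}
\item If $q=3$, then $\fol$ is given by a circle action on $\RR^4$.
\item If $q=4$, then the sphere has singular leaves. They are finite in number, and their infinitesimal foliations are circle actions on $S^3$.
\end{itemize}

\subsection{Basic polynomials}
By \cite{LR}, the algebra $\A$ of polynomials that are constant on leaves is graded, finitely generated, and separates leaves. We fix a polynomial map $\pi$ whose components generate $\A$. Taking mean values over the leaves defines a degree preserving projection $\Av:\RR[V]\to\A$. Every smooth basic function is a smooth function of $\pi$ \cite{MR1}. At a generic point $p$ the gradients $\nabla f(p)$, $f\in\A$, fill $H_p$. We use them to identify the normal spaces along $L_p$ with each other, and with the space of basic fields along $L_p$.

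\subsection{Tensors}
Let $p$ be generic and $x=\nabla f(p)$. In terms of the shape operator $S$ and O'Neill's tensor $A$, define
\[
J_x:E_p\to V,\qquad J_xv=\Hess f(v)=-S_xv-A_x^*v .
\]
This is linear in $x$, and $J_p$ is the inclusion. The fields $t\mapsto J_{p+tx}v$ are the holonomy Jacobi fields, so $\im J_x=E_x$. We will use the following fact from \cite[Section 2]{Ra1}: for basic fields $X,Y,Y'$,
\begin{equation}\label{const}
\det(\lambda-S_X)\ \text{ and }\ \scal{S_X^jA_XY,A_XY'}\ \text{ are constant along leaves.}
\end{equation}

\begin{lem}\label{avg}
For $f\in\A\otimes\CC$ let $F_f=\mathrm{id}+\nabla f$. Then $\Av(G\circ F_f)=(\Av G)\circ F_f$ for every polynomial $G$.
\end{lem}
\begin{proof}
If $f$ is real and small, $F_f$ maps a generic leaf diffeomorphically onto a leaf. Its Jacobian is constant by \eqref{const}, which gives the identity there. Both sides are polynomial in the point and in $f$.
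\end{proof}

\subsection{Horizontal lines}
\begin{lem}\label{lines}
Let $(p,X)$ be a generic horizontal pair.
\begin{enumerate}
\item $J_x$ is injective on $E_p\otimes\CC$ for every nonzero $x\in\CC p+\CC X$.
\item The vectors $S_X^jA_XY$, with $j\geq0$ and $Y\in H_p$, span $E_p$.
\item For small $t$ one has
\begin{equation}\label{normal}
H_{p+tX}=\{Y+t(1-tS_X)^{-1}A_XY \mid Y\in H_p\},
\end{equation}
and these spaces together span $V$.
\item The number $k$ is determined by the metric of $V/\fol$.
\item A linear vector field tangent to the leaves and vanishing at $p$ is zero.
\end{enumerate}
\end{lem}
Part (2) is Kalman's controllability condition. For representations, (4) is \cite[Proposition 1.1]{GL1}; see also \cite{AR}.

\begin{proof}
(1) Horizontal pairs based on a singular stratum form a set of dimension at most $n+q-3$. The bases of the planes that they span form a set of dimension at most $n+q-2$. So a generic horizontal plane contains no nonzero singular point, which settles the case of real $x$. If $t$ is not real, $J_{p+tX}$ is injective because $1-tS_X$ is invertible.

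(2) The orthogonal complement of the span is $S_X$-invariant and lies in $\ker A_X^*$. An eigenvector in it, with eigenvalue $\lambda$, would be killed by $J_{X+\lambda p}$.

(3) The right hand side of \eqref{normal} is $(\im J_{p+tX})^\perp$. Now expand in $t$ and use (2).

(4) The map $H_p\to V/\fol$ is the exponential map at $L_p$. By \eqref{normal}, the pulled back metric at $p+tX$ gives the covector $Y$ the squared norm $|Y|^2+t^2|(1-tS_X)^{-1}A_XY|^2$. This determines the Gram matrix of the vectors in (2), which has rank $k$.

(5) Such a field $\xi$ is skew and commutes with basic gradients, so $\xi x=J_x(\xi p)=0$ for $x\in H_p$. The same argument at $p+tX$ shows that $\xi$ vanishes on $H_{p+tX}$, and (3) applies.
\end{proof}

\section{The geometry of the complexified foliation}\label{cplx}

\subsection{Vertical fields and horizontal pairs}
We extend $\scal{\,,}$ bilinearly to $V_\CC$. The \emph{null cone} is $\N=\pi^{-1}(\pi(0))\subseteq V_\CC$. It lies in the quadric $Q=\{r=0\}$. A \emph{vertical field} is a polynomial vector field on $V_\CC$ that annihilates $\A$. The vertical fields form the kernel of $d\pi$. They therefore define a reflexive sheaf $\E$ of rank $k$ on $\PP(V_\CC)$, which we twist so that its global sections are the \emph{linear} vertical fields. By flatness, every holomorphic or formal vector field annihilating $\A$ is locally a combination of vertical fields.

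Let $\Omega\subseteq V_\CC$ be the set of points $x$ at which the vertical fields span a $k$-dimensional space $E_x$, and put $H_x=E_x^\perp$. The complement of $\Omega$ has codimension at least $2$. On $\Omega$ we have a holomorphic foliation with conormal bundle $H$. The bilinear form on $H$, which may be degenerate, descends to its local quotients.

Let $\M\subseteq V_\CC\times V_\CC$ be the closure of $\{(p,x)\mid p\in\Omega,\ x\in H_p\}$. It is irreducible of dimension $n+q$. The real horizontal pairs are Zariski dense in it, so it is invariant under $GL_2(\CC)$. We call the planes spanned by pairs in $\M$ \emph{horizontal}. The tensor $J$ extends to all $p\in\Omega$ by $\scal{J_xv,w}=-\scal{x,D_w\tilde v}$, where $\tilde v$ is a vertical field extending $v$. Then
\begin{equation}\label{tangent}
T_{(p,x)}\M=\{(\dot p,\dot x)\mid \scal{\dot x,v}=\scal{\dot p,J_xv}\text{ for all }v\in E_p\}.
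\end{equation}

\begin{lem}\label{generic}
\begin{enumerate}
\item For $p\in\Omega$ and $x\in H_p$, one has $x\in\Omega$ if and only if $J_x$ is injective. In this case $E_x=\im J_x$.
\item A generic horizontal plane is nondegenerate. Away from $0$ it lies in $\Omega$, misses any given algebraic cone of codimension $2$, and is transverse to any given conical hypersurface.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{tangent}, the second projection of $\M$ is a submersion at $(p,x)$ exactly when $J_x$ is injective. By the symmetry of $\M$, this holds if $x\in\Omega$. Conversely, if it is a submersion, the tangent spaces to its fibers along a local section extend the bundle $H$ holomorphically to $x$, with fiber $(\im J_x)^\perp$.

(2) The first two claims follow from (1) and Lemma \ref{lines}. The pairs $(p,x)$ with $p\in\Omega$ in a cone of codimension $2$ have codimension $2$ in $\M$, and their $GL_2$-orbits sweep out a set of codimension at least $1$. The same count applies to the pairs tangent to an irreducible hypersurface $R$, unless $H_p\subseteq T_pR$ along $R$. In that case the flow $(p,x)\mapsto(p+tx,x)$ would preserve the condition $p\in R$. Every horizontal plane meeting $R\cap\Omega$ would then lie in $R$, which is false for a generic one.
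\end{proof}

\begin{lem}\label{realpoints}
At a real point $s\neq0$ the vertical fields span $T_sL_s\otimes\CC$. If $s$ is regular, or has a homogeneous infinitesimal foliation, then $\E$ is locally free at $s$.
\end{lem}
\begin{proof}
The first claim follows by applying flatness to the Taylor series of smooth fields tangent to $\fol$. The flows of vertical fields then identify a complex neighborhood of $s$ with the product of a plaque and a neighborhood in $s+\nu_sL_s\otimes\CC$, in such a way that $\pi$ depends only on the second factor. On $\nu_sL_s$ the leaves of $\fol$ cut out the product of the infinitesimal foliation with a foliation by points.

So it suffices to show that $\E$ is free for a homogeneous foliation without boundary. Let $\mathfrak g$ be the Lie algebra of the group. By Lemma \ref{lines}, $\dim\mathfrak g=k$, and $\xi\mapsto\xi x=J_x(\xi p)$ is injective at all nonzero points of a generic horizontal plane. Thus $\mathfrak g\otimes\mathcal O\to\E$ is an isomorphism outside codimension $2$, and hence everywhere.
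\end{proof}

\subsection{Bad components}
Let $\D=\{(p,x)\in\M\mid p\in\Omega,\ x\notin\Omega\}$. For generic $p$, its fiber $\D_p$ has codimension at least $2$ in $H_p$. A \emph{bad component} is an irreducible component $D$ of $\D$ that dominates $\Omega$ and has codimension $2$ in $\M$. We write $Z(D)$ for the closure of its second projection.

\begin{lem}\label{parallel}
Let $D$ be a bad component, $p$ a generic real point, and $z\in D_p$. Then the basic extension of $z$ lies in $D_{p'}$ for all $p'\in L_p$. If a polynomial $G$ vanishes on $Z(D)$, so does $\Av G$.
\end{lem}
\begin{proof}
Let $B$ be the set of complex $x\in H_p$ such that $\det S_x=0$ and the Gram matrix of the vectors $S_x^jA_xY$ has rank less than $k$. The second condition defines a proper subset that is invariant under $x\mapsto x+\lambda p$, while the first holds for only finitely many $\lambda$. So $B$ has codimension at least $2$. By \eqref{const} it is the same set at all $p'\in L_p$, and it contains $\D_{p'}$.

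Hence $D_p$ is a union of components of $B$. The condition that a given component lies in $D_{p'}$ is analytic in $p'$. As $p$ is generic, it holds on all of $L_p$ if it holds at $p$. For the last claim, write $z=F_f(p)$ and apply Lemma \ref{avg}. Such points $z$ are Zariski dense in $Z(D)$.
\end{proof}

The next proof adapts the minimal vectors of Kempf and Ness \cite{KN} to a setting without a group.

\begin{prop}\label{KN}
\begin{enumerate}
\item If $(a,b)\neq0$ is a real horizontal pair, then $a+ib\notin\N$.
\item Suppose that all infinitesimal foliations are homogeneous. If $D$ is a bad component and $Z(D)\not\subseteq\N$, then $\E$ is locally free at the generic point of $Z(D)$.
\end{enumerate}
\end{prop}

\subsection*{Proof of (1).}
Put $z=a+ib$. We first show that, up to a complex factor, $z=F(s)$, where $s\neq0$ is real and $F=F_{tf}$ with $f\in\A$ and $t\notin\RR$. If $a$ and $b$ are dependent, take $f=0$. Otherwise choose two close independent points $c,s$ in the real plane that they span. The squared distance to $L_c$ is smooth and basic near $L_s$, with gradient $2(s-c)$ at $s$. Hence $s-c=\nabla f(s)$ for some $f\in\A$, and the claim follows.

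Since $t$ is not real, $F$ is injective on $V$ and is a local biholomorphism at every real point. The Hermitian norm $\|F\|$ is constant on $L_s$. Put $\psi=1+\scal{\cdot,\bar z}/\|z\|^2$. On $L_s$ we have
\[
|\psi\circ F|\leq2,\qquad \mathrm{Re}\,\psi\circ F=2-\frac{\|F-z\|^2}{2\|z\|^2},
\]
with equality in the first relation only at $s$. Moreover $s$ is a critical point of $\psi\circ F|_{L_s}$. Indeed, for $v\in T_sL_s$ both $v$ and $\Hess f(v)$ are orthogonal to $s$ and to $\nabla f(s)$, because $\scal{\nabla f,\mathrm{id}}$ and $|\nabla f|^2$ are basic. For any polynomial $G$, Lemma \ref{avg} and Laplace's method now give
\begin{equation}\label{laplace}
\Av(G\psi^j)(z)=\frac1{\mathrm{vol}\,L_s}\int_{L_s}(G\psi^j)\circ F
=c_0\,2^j\,j^{-\dim L_s/2}\,\big(G(z)+o(1)\big)
\end{equation}
as $j\to\infty$, with $c_0\neq0$. If $z\in\N$ and $G=1$, the left hand side equals $\psi(0)^j=1$, a contradiction.

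\subsection*{Proof of (2).}
Take $x\in Z(D)\setminus\N$ and generic points $x_j\to x$. Along the whole fiber of $\pi$ through $x_j$, the differential $d\pi$ has rank $q$. A point $z_j$ of smallest Hermitian norm in this fiber therefore satisfies $\bar z_j\in H_{z_j}$. Since $\|z_j\|\leq\|x_j\|$, a subsequence converges to some $z=a+ib$ with $\pi(z)=\pi(x)$ and $(z,\bar z)\in\M$. Then $z\neq0$ and $(a,b)\in\M$. By Lemma \ref{realpoints} the pair $(a,b)$ is horizontal. Rescale $x$ and $z$ so that $z=F(s)$ as above.

If $G$ vanishes on $Z(D)$, then $\Av(G\psi^j)(z)=\Av(G\psi^j)(x)=0$ by Lemma \ref{parallel}. By \eqref{laplace}, $G(z)=0$. Therefore $z\in Z(D)$. By Lemma \ref{avg}, the local biholomorphism $F$ pulls back basic polynomials to basic polynomials, so it identifies the germs of $\E$ at $s$ and at $z$. The first one is free by Lemma \ref{realpoints}.\qed

\subsection{A homogeneity criterion}
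Foliations of projective space with trivial tangent sheaf come from linear Lie algebras, see for instance \cite{CP}. We detect triviality by Horrocks' criterion in the form of \cite{AY}: a reflexive sheaf on $\PP^d$, $d\geq3$, is a sum of line bundles if its restriction to some hyperplane is.

\begin{prop}\label{horrocks}
Suppose that $\fol$ is inhomogeneous and all its infinitesimal foliations are homogeneous. Then there is a bad component $D$ with $Z(D)\subseteq\N$.
\end{prop}
\begin{proof}
Suppose not, and let $p$ be generic. By Proposition \ref{KN}, the points of $H_p$ at which $\E$ is not locally free have codimension at least $3$. As $q\geq3$, we can choose a projective plane $\Pi\subseteq\PP(H_p)$ that misses them and meets $\PP(\D_p)$ in a finite set. Outside this finite set the sections $x\mapsto J_xv$, $v\in E_p$, trivialize the vector bundle $\E|_\Pi$. By Hartogs' theorem, $\E|_\Pi$ is trivial.

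The restrictions of $\E$ to the members of a general flag of linear spaces containing $\Pi$ are reflexive. Along $\Pi$ this is clear, and elsewhere it is Bertini's theorem \cite[Section 1.1]{HL}. Repeated use of Horrocks' criterion gives $\E\cong\mathcal O^k$.

Thus the real linear vertical fields span the tangent spaces of the regular leaves. They annihilate $r$, so they are Killing fields. The identity component of the stabilizer of $\pi$ in $O(V)$ is then transitive on the regular leaves, and by continuity on all leaves. This is a contradiction.
\end{proof}

\section{Inhomogeneous foliations: subcases}\label{cases}

In Sections \ref{cases}--\ref{caseII}, $\fol$ is inhomogeneous and its infinitesimal foliations are homogeneous, unless otherwise stated. By \S\ref{nobdry}, $k\geq4$ and $q\geq4$.

We say that an irreducible conical hypersurface $R\subseteq V_\CC$ has \emph{rank two} if the bilinear form on $H_p$ has rank $2$ for generic $p\in R$. The rank cannot be smaller, by Lemma \ref{generic}. We distinguish two cases:
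\begin{itemize}
\item[I.] The quadric $Q$ has rank two.
\item[II.] The quadric $Q$ does not have rank two, but some other hypersurface does.
\end{itemize}

\begin{prop}
One of these cases occurs.
\end{prop}
\begin{proof}
Suppose not. Then the complement of the set $\Omega'\subseteq\Omega$ where $H_p$ has rank at least $3$ has codimension at least $2$ in $V_\CC$. The variety
\[
\mathcal Q=\{(p,x)\in\M\mid p\in\Omega',\ r(x)=0\}
\]
is normal, and its fibers over $\Omega'$ are reduced and irreducible.

We claim that every divisor on its generic projective fiber, a smooth quadric over the field $\CC(V)$, is a hypersurface section. For $q\geq5$ this is Klein's theorem. For $q=4$ it holds if the discriminant is not a square, because the Galois group then exchanges the two rulings. Up to squares, the discriminant of $H$ is that of $E$. By \S\ref{nobdry} there is a singular point $s$ whose infinitesimal foliation is generated by an invertible skew matrix $\xi$ on $\RR^4$. Take a frame of $\E$ near $s$ as in the proof of Lemma \ref{realpoints}. Its Gram determinant vanishes to second order at $s$, and the quadratic term restricts on $\RR^4$ to a nonzero multiple of $|\xi x|^2$. So it is not a square, and the claim follows.

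Let $D$ be given by Proposition \ref{horrocks}. It defines a divisor in $\mathcal Q$, which on the generic fiber is the divisor of a function $h(p,x)$, homogeneous of some degree $j\geq1$ in $x$. The other zeros and poles of $h$ are full preimages of hypersurfaces in $V_\CC$. After dividing by a rational function of $p$, we may therefore assume that $h$ is regular on $\mathcal Q$ and vanishes only on $D$.

A generic $x\in Q$ is not in $\N$, by Proposition \ref{KN}(1). So $h(\cdot,x)$ has no zeros on $H_x\cap\Omega'$. The complement of this set in $H_x$ has codimension at least $2$ by Lemma \ref{generic}. Hence $h(\cdot,x)$ is constant, and $h$ depends only on $x$.

Consider the space of real orthonormal horizontal pairs $(p,X)$ with $p$ regular. It is an $S^{q-2}$-bundle over the regular part of the sphere, so it is simply connected. The function $h(p,p+iX)$ has no zeros on it, again by Proposition \ref{KN}(1). Along a generic horizontal great circle, however, $p+iX$ is multiplied by $e^{-i\theta}$, so this function has winding number $-j\neq0$. This is a contradiction.
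\end{proof}

\section{Inhomogeneous foliations: case I}\label{caseI}

We prove that in case I one has $\kappa(\fol)\geq4$ and $n>8$. The first lemma holds for every foliation without boundary with $q\geq3$. Let $C\subseteq\M$ be the closure of the set of pairs $(p,x)$ with $p$ generic and $\scal{p,x}=\scal{x,x}=0$. It has dimension $n+q-2$ and is invariant under $p\mapsto p+tx$. For $q\geq4$ it is irreducible.

\begin{lem}\label{four}
\begin{enumerate}
\item If $Q$ has rank two, then $\kappa(\fol)\geq4$.
\item If a polynomial $G$, not divisible by $r$, satisfies $G(x)=0$ for all $(p,x)\in C$, then $Q$ has rank two.
\end{enumerate}
\end{lem}
\begin{proof}
The quadric has rank two exactly when $H_z\cap z^\perp$ is isotropic for generic $z\in Q$.

(1) Let $p,X,Y\in H_p$ be real and orthonormal, with $(p,X)$ generic, and let $z=p+iX$. As in \eqref{normal}, the vector $Y+i(1-iS_X)^{-1}A_XY$ lies in $H_z\cap z^\perp$. Since it is isotropic,
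\[
1=\scal{(1-iS_X)^{-2}A_XY,A_XY}\leq|A_XY|^2 .
\]
By O'Neill's formula, the corresponding curvature is $1+3|A_XY|^2\geq4$.

(2) The pairs $(p,z)$ with $z\in Q$ generic and $p\in H_z\cap z^\perp$ form an irreducible set. It is not contained in $C$, so its first projection is not dense in $V_\CC$. The closure of this projection is irreducible and contains $Q$. It therefore equals $Q$, which means that $H_z\cap z^\perp$ is isotropic.
\end{proof}

\begin{prop}\label{eight}
In case I one has $n>8$.
\end{prop}

Suppose that $n\leq8$, so that $k=q=4$. We show that $\fol$ is homogeneous, by constructing a connection on the leaves as in \cite{GG,Ol}. There are two steps:
\begin{enumerate}
\item A generic leaf $L$ carries a space $\mathcal W$ of vector fields that trivializes $TL$, has constant inner products, and equals the span of the fields $S_X^jA_XY$ for every generic basic field $X$.
\item The foliation is homogeneous.
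\end{enumerate}

\subsection*{Proof of (1).}
Fix a generic $p\in L$. For generic complex $X\in H_p\cap p^\perp$, the fields $S_X^jA_XY$ span $TL\otimes\CC$ and have constant inner products. So there is a unique metric connection $\nabla^L+\omega_X$ that makes them parallel, and it makes $S_X$ parallel too. For $u\in E_p$, the skew endomorphism $\omega_X(u)$ is rational in $X$ and homogeneous of degree $0$. It is enough to show that it has no poles, since it is then independent of $X$.

In the equations
\[
[\omega_X(u),S_X]=-\nabla^L_u(S_X),\qquad \omega_X(u)A_XY=-\nabla^L_u(A_XY),
\]
the right hand sides are polynomial in $X$. Let $\Phi\neq0$ be the leading Laurent coefficient of $\omega_X(u)$ at a generic point $X$ of a polar divisor. Then $\Phi$ is skew, commutes with $S_X$ and kills $\im A_X$. Its image is thus an $S_X$-invariant subspace of $\ker A_X^*$. On this image $S_X$ is self-adjoint for the symplectic form $(\Phi v,\Phi w)\mapsto\scal{\Phi v,w}$, so its eigenspaces there have even dimension. Hence for some $z=X+\lambda p=a+ib$ the space $K=\ker J_z$ has dimension at least $2$. We may assume that $X$ is not a multiple of a real vector, so that $p,a,b$ are independent.

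If $K\cap\bar K\neq0$, then $J_a$ and $J_b$ have a common real kernel vector, and the plane spanned by $a$ and $b$ consists of singular points. But the sphere has finitely many singular leaves. Each of them meets $H_p$ in critical points of $\scal{p,\cdot}$, and these are finite in number for generic $p$. So $K\oplus\bar K=E_p\otimes\CC$. For $v\in K$ we have
\[
\scal{A_ab,v}=-\scal{J_av,b}=i\scal{J_bv,b}=0 .
\]
Therefore $A_ab=0$, contradicting $\kappa(\fol)\geq4$.

\subsection*{Proof of (2).}
Let $\mathcal U_L$ be the sum of $\mathcal W$ and the space of basic fields along $L$. It is an $n$-dimensional space of $V$-valued functions on $L$ with constant inner products. By \eqref{normal}, for generic $X$ it is spanned by the functions $p\mapsto\nabla f(p+tX(p))$, with $f\in\A$ and $t\in\RR$. This description is the same for all leaves along the line. Hence the spaces $\mathcal U_L$ correspond to each other under the maps $p\mapsto p+tX(p)$ for small $t$. By continuity this holds for all $X$.

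Given $p,p'\in L$, let $g\in O(V)$ satisfy $g\,u(p)=u(p')$ for all $u\in\mathcal U_L$. Then $gp=p'$. By the above, $g$ sends each short horizontal polygon starting at $p$ to the polygon starting at $p'$ with the same projection. So $\pi\circ g=\pi$ at the endpoints of such polygons.

These endpoints fill a neighborhood of $p$. Indeed, the local diffeomorphisms $F_{tf}^{-1}\circ F_{sf'}\circ F_{tf}$ move points along horizontal polygons. Their $s$-derivatives at $p$ fill the spaces $(1+t\Hess f)^{-2}H_p$, which span $V$ by Lemma \ref{lines}(2). Thus $\pi\circ g=\pi$ everywhere. The stabilizer of $\pi$ is therefore transitive on generic leaves, and $\fol$ is homogeneous.\qed

\section{Inhomogeneous foliations: case II}\label{caseII}

\begin{prop}\label{propII}
In case II, some infinitesimal foliation of $\fol$ lives on a sphere of dimension at least $8$ and has $\kappa\geq4$.
\end{prop}

Let $R$ be the union of all hypersurfaces of rank two. It is invariant under conjugation, so it has a real, reduced, homogeneous equation $\rho$. This equation is not divisible by $r$. We call $\{p+tx\mid t\in\CC\}$ a \emph{null line} if $(p,x)\in C$. The idea is that null lines meet $R$ in such a special way that $\rho$ must be quadratic. We proceed in five steps:
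\begin{enumerate}
\item $\rho$ is basic, and $\scal{\nabla\rho,\nabla\rho}\neq0$ at generic points of $R$.
\item A generic null line lies in $\Omega$.
\item $\rho$ has degree $2$, and has a double root on a generic null line.
\item There are an orthogonal splitting $V=V_1\oplus V_2$ into saturated subspaces and a number $\omega>1$ such that every real horizontal pair satisfies
\begin{equation}\label{ratio}
|p_1\wedge x_1|=\omega\,|p_2\wedge x_2| .
\end{equation}
\item The infinitesimal foliation along $V_2$ has the required properties.
\end{enumerate}

\subsection*{Proof of (1).}
The rank of $H$ is constant along the complex leaves in $\Omega$. So if $p$ is real and generic and $x\in R\cap H_p\cap\Omega$, the basic extension of $x$ along $L_p$ stays in $R$. By Lemma \ref{avg}, $\Av\rho$ vanishes at $x$. Such points are Zariski dense in $R$, so $\Av\rho$ is a constant multiple of $\rho$. The multiple is not zero, because $\rho$ has no zeros on the connected set of real regular points.

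At a generic $p\in R$, the space $H_p$ is the sum of its radical and a nondegenerate plane through $p$ that is transverse to $R$. The vector $\nabla\rho\in H_p$ is orthogonal to $p$ but not to this plane. As $r(p)\neq0$, it is not isotropic.

\subsection*{Proof of (2).}
Otherwise, counting dimensions, there is a bad component $D$ whose generic point $(p,z)$ satisfies
\[
r(z)\neq0,\qquad r(p)r(z)=\scal{p,z}^2 .
\]
By Proposition \ref{KN}, $\E$ has a local frame $e_1,\dots,e_k$ at $z$. The functions $(p',x)\mapsto\scal{p',e_i(x)}$ vanish on $\M$. By \eqref{tangent}, their differentials along $\M$ have the form $(J_xv_i,-v_i)$ with $v_i\in E_{p'}$, where $J_xv_i=e_i(x)$. The $v_i$ are independent outside $\D$, which has codimension $2$. Hence they are independent everywhere near $(p,z)$, and these $k$ functions cut out $\M$ there.

It follows that, near $(p,z)$, the part of $\M$ lying over $Z=Z(D)$ is a vector bundle with fiber $(\im J_z)^\perp$. This part is contained in $\D$ and contains $D$, so it coincides with $D$. The equation of $D$ now says that $(\im J_z)^\perp\cap z^\perp$ is isotropic. In particular the vector $x=p-\scal{p,z}z/r(z)$ is orthogonal to $(\im J_z)^\perp$. So $x\in\im J_z$, and $\im J_z\subseteq T_zZ$ by Lemma \ref{parallel}. Since $x\in H_p$, the vector $(0,x)$ is tangent to $D$, and so is $(0,p)$.

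Thus the cone $D_p$ is invariant under translation by $p$, and contains $p$. This is impossible, since $p\in\Omega$.

\subsection*{Proof of (3).}
Take a generic null line, normalized so that it lies in the complex sphere $\{r=1\}$. It is a horizontal geodesic of this sphere. On a local quotient, the bilinear form on $H_p\cap p^\perp$ defines a quadratic form $\Gamma$ on covectors, and our line projects to a solution of Hamilton's equations for $\frac12\Gamma$, with energy zero.

Let the line meet $R$ at $p_0$, at time $t=0$. If $\Gamma$ vanished at $p_0$, the cotangent fiber there would be invariant under the flow. The line would then stay in one leaf, hence in $R$, which is not the case. So $\Gamma\neq0$ at $p_0$, and the fiber of $C$ over $p_0$ has dimension at most $q-2$. By a dimension count, $p_0$ is a generic point of a component of $R$.

By step (1) there are Fermi coordinates $(s,y)$ along the image of $R$, with dual coordinates $(\sigma,\eta)$. Since $\Gamma$ has rank one on $R=\{s=0\}$, it takes the form
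\[
\Gamma=\sigma^2+s\,\Gamma'(s,y,\eta).
\]
At $t=0$ we have $s=\sigma=0$. Hamilton's equations read
\[
\dot s=\sigma,\qquad\dot\sigma=-\tfrac12\Gamma'+O(s),\qquad\dot y=O(s),\qquad\dot\eta=O(s).
\]
They give $s=O(t^2)$, so $y$ and $\eta$ are constant up to $O(t^3)$. Hence $s=ct^2+O(t^4)$. Here $c\neq0$, since otherwise the solution would be stationary. As $\rho$ is the product of $s$ and a unit in $(s,y)$, we obtain
\[
\rho=c't^2+O(t^4),\qquad c'\neq0 .
\]

This holds at every root. So along the line $\rho=U^2$, where the polynomial $U$ has simple roots and $U''$ vanishes at each of them. Hence $U''=0$, and $\rho$ has degree at most $2$ on the line. By Lemma \ref{four}(2), the leading coefficient $\rho(x)$ is not zero. Therefore $\deg\rho=2$.

\subsection*{Proof of (4).}
The eigenspaces $V_i$ of the basic quadratic form $\rho$ are saturated, and the squared norms $r_i$ of the projections onto them are basic \cite{MR2}. By step (1), $\rho$ is not a multiple of any $r_i$. So at a generic $p\in R$ the components $p_i\in H_p$ are mutually orthogonal and not isotropic. There are thus exactly two of them, and $\rho=\alpha r_1+\beta r_2$ with $\alpha,\beta$ distinct and nonzero.

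Fix a generic $p$. By step (3), the quadratic form $\rho(p)\rho(x)-\rho(p,x)^2$ on $H_p/\CC p$ vanishes on the isotropic cone of $|p\wedge x|^2$. The two forms are therefore proportional. Taking $x=p_1$ shows that the factor is $\alpha\beta$. On expanding, this becomes
\[
\alpha\,|p_1\wedge x_1|^2=\beta\,|p_2\wedge x_2|^2 .
\]
By continuity it holds for all horizontal pairs. Since $q>2$, the two sides do not vanish identically, so $\alpha\beta>0$. After numbering the $V_i$ suitably we get \eqref{ratio}.

\subsection*{Proof of (5).}
Let $S_i$ be the unit sphere of $V_i$, and $n_i=\dim V_i$. By \eqref{ratio}, a horizontal pair contained in $V_i$ is linearly dependent. So each $S_i$ is a single leaf. Let $\fol^1$ be the foliation induced on the normal sphere $S_1$ at a point of $S_2$, and define $\fol^2$ on $S_2$ in the same way. Both are homogeneous and without boundary, and their leaf spaces have dimension $q-2\geq2$.

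Every leaf in $S_1\times S_2$ is a fiber bundle over either factor. The fibers are connected, because the factors are simply connected. So the leaf spaces $Y_1$ and $Y_2$ of $\fol^1$ and $\fol^2$ are both identified with $(S_1\times S_2)/\fol$. Applied to the gradient of a basic function, \eqref{ratio} says that distances in $Y_2$ are $\omega$ times those in $Y_1$.

We first show that $\kappa(\fol^1)\geq4$. The algebra $\A$ is bigraded, since $\nabla r_1$ preserves it. Choose a nonconstant $f\in\A$, of bidegree $(d_1,d_2)$, that is divisible by neither $r_1$ nor $r_2$. Horizontal geodesics of $S_1$ and $S_2$ with the same projection satisfy
\[
f(\exp_{p_1}tx_1,\,p_2)=f(p_1,\,\exp_{p_2}tx_2),
\]
where $x_2$ depends linearly on $x_1$ and $|x_2|=\omega|x_1|$. Comparing the highest frequencies along a generic geodesic gives $d_1=\omega d_2$. The identity extends holomorphically to complex $x_1$. For isotropic $x_1$ it reads $f(p_1+tx_1,p_2)=f(p_1,p_2+tx_2)$. As $d_2<d_1$, we get $f(x_1,p_2)=0$. Lemma \ref{four}, applied to $\fol^1$, gives $\kappa(\fol^1)\geq4$. In particular $\fol^1$ has no point leaves, so it is the infinitesimal foliation along $S_2$.

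It remains to exclude $n_1\leq8$. Put $m=q-3$. Along a generic geodesic of $Y_i$, the conjugate points at distances $\theta\in(0,\pi)$ correspond, with multiplicity, to the principal curvatures $\cot\theta$. At distance $\pi$ there is a conjugate point of the full multiplicity $m$. This makes $n_i-2$ conjugate points per length $\pi$, so
\[
n_1-2=\omega\,(n_2-2).
\]
Write $\omega=a/b$ in lowest terms. A normal Jacobi field in $Y_1$ that vanishes at $\theta$ also vanishes at $\theta\pm\pi$ and at $\theta\pm\pi/\omega$, and hence at $\theta+\pi/a$. Therefore
\[
(a-1)\,m\leq\dim\fol^1=n_1-2-m .
\]
If equality holds, the principal curvatures of the regular leaves are bounded. Then $\fol^1$ has no singular leaves, and its dimension is odd.

If $m=1$, then $n_1=4$ by \S\ref{nobdry}. So $n_2=3$ and $k=3$, which is excluded. If $m\geq2$ and $n_1\leq8$, the only solution of these conditions is $\omega=2$, $n_1=8$, $n_2=5$. Then $\fol^2$ is a homogeneous foliation of $S^4$ of dimension at most $1$, so it has a point leaf. The corresponding leaf of $\fol$ in $S_1\times S_2$ is the graph of a fiber bundle $\varphi:S^7\to S^4$. By the Gysin sequence, $\varphi$ has Hopf invariant $\pm1$.

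By the slice theorem \cite{MR1}, the normal bundle $S_1\times V_2$ of $S_1$ has a metric connection whose parallel transport preserves the leaves of $\fol$. Its holonomy group is connected and fixes the section $\varphi$. By Lemma \ref{lines}(5) it has dimension at most $1$. So the bundle $\varphi^\perp=\varphi^*TS^4$ over $S^7$ is trivial, and $\varphi$ lifts to $Sp(2)$. But the image of $\pi_7(Sp(2))\to\pi_7(S^7)$ is $12\mathbb Z$. The Hopf invariant of $\varphi$ is then divisible by $12$, a contradiction.\qed

\section{Proof of the Main Theorem}\label{last}

The implication (a)$\Rightarrow$(b) is obvious. For (b)$\Rightarrow$(c), and only there, we use the following consequence of Gorodski's classification of the actions with $\kappa>1$.

\begin{teor}[see {\cite[Theorem 1.1]{Go}}]\label{gor}
Let a compact connected group act isometrically on $S^{n-1}$, with an orbit space of dimension at least $2$ and without boundary. If $\kappa\geq4$, then $n\leq8$.
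\end{teor}

\subsection*{Proof of (b)$\Rightarrow$(c).}
Let $V/\fol$ be isometric to $V'/G$. Let $s\in V$ and $s'\in V'$ be corresponding points, possibly the origins, with normal spaces $\nu$ and $\nu'$. The common tangent cone at these points is a quotient of $\nu/\fol$ by a finite group, and also a quotient of $\nu'/G_{s'}^0$ by a finite group. In particular neither of these two spaces has boundary.

Their regular parts are simply connected orbifolds, because the regular parts of $\nu$ and $\nu'$ are simply connected and the leaves are connected. By \cite{LT}, orbifold points correspond to polar infinitesimal foliations. A polar foliation of positive dimension has boundary. So both regular parts are the universal orbifold cover of the orbifold part of the tangent cone. They are therefore isometric, and so are their completions $\nu/\fol$ and $\nu'/G^0_{s'}$.

The maximal Euclidean factors of these cones come from the point leaves \cite{MR2}. Splitting them off when $s\neq0$, we see that every slice of $\fol$ has the same leaf space as a representation of a connected group. By Lemma \ref{lines}(4), the two spheres have the same dimension. Theorem \ref{gor} now gives (c).

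\subsection*{Proof of (c)$\Rightarrow$(a).}
Suppose that $\fol$ is inhomogeneous, and choose an inhomogeneous slice $\fol'$ on a sphere of the smallest possible dimension. The infinitesimal foliations of $\fol'$ are again slices of $\fol$, so they are homogeneous, and Section \ref{cases} applies to $\fol'$. In case I, $\fol'$ violates (c) by Lemma \ref{four} and Proposition \ref{eight}. In case II, one of its infinitesimal foliations violates (c) by Proposition \ref{propII}.\qed

\end{document}
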